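\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Bernstein and Compactness Theorems for Stable Lagrangian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study smooth oriented surfaces that are stable for the
Schoen-Wolfson problem of minimizing area among Lagrangians. We prove
a Bernstein theorem in $\C^2$: under a growth condition on the area
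and the mean curvature, a properly immersed stable surface is special
Lagrangian or a round cylinder. In particular, no union of non-flat
Schoen-Wolfson cones has a stable oriented smoothing, of any genus.
When the Maslov class vanishes, we bound the $L^4$ norm of the mean
curvature by the area alone, in any Calabi-Yau surface. It follows
that a sequence of such surfaces with bounded area has a limit which
is a branched Hamiltonian stationary immersion off a discrete set and
has no Schoen-Wolfson singularities. None of these results requires a
bound on the topology or on the second fundamental form.
\end{abstract}

\section{Introduction}

Schoen and Wolfson \cite{sw} proposed to construct special Lagrangians
by minimizing area among Lagrangian surfaces. The proposal rests on a
rigidity fact: a smooth closed critical point of this constrained
problem in a Calabi-Yau surface is special Lagrangian. Minimizers may
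have singularities modelled on certain cones $C_{pq}$, and then the
conclusion fails \cite{wo}. Gaia, Li and Orriols \cite{glo} recently
showed that all the cones $C_{q+1,q}$ minimize among Lagrangian disks.
The rigidity also fails for smooth surfaces that are not closed. Lee
and Wang \cite{lw} found complete smooth critical points in $\C^2$
which are asymptotic to pairs of these cones and are not minimal.

For minimal surfaces, the passage from closed surfaces to complete
surfaces and to local estimates is made by means of stability, as in
\cite{ssy}, \cite{ss} and \cite{mi}. In this article we make this
passage for the Lagrangian problem.

The ambient space $M$ is $\C^2$ or, more generally, a Calabi-Yau
surface, with complex structure $J$ and parallel holomorphic two-form
$\Omega$. We normalize $\Omega$ so that it equals $dz^1\wedge dz^2$ in
a suitable unitary frame. Unless stated otherwise, a surface is a
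smooth Lagrangian immersion $F:\Sigma\to M$ of an oriented surface
without boundary. Its Lagrangian angle $\beta:\Sigma\to\R/2\pi\Z$ and
its mean curvature vector $H$ satisfy
\begin{equation}\label{mcv}
F^*\Omega=e^{i\beta}\,dA,\qquad H=J\nabla\beta .
\end{equation}
The surface is {\it graded}, or of zero Maslov class, if $\beta$ lifts
to a real-valued function. Lagrangian variations of $\Sigma$
correspond to closed one-forms $\alpha$, and Hamiltonian variations to
exact ones. The first variation of area is $-\int\la d\beta,\alpha\ra$.

\begin{dfn}
A surface is Lagrangian stationary if $\int\la d\beta,\alpha\ra=0$ for
every closed one-form $\alpha$ with compact support. It is Hamiltonian
stationary if $\Delta\beta=0$. A Hamiltonian stationary surface is
Hamiltonian stable if the second variation of area is non-negative for
the Hamiltonian variations $J\nabla f$, $f\in C_0^\infty(\Sigma)$. We
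call a surface stable if it is Lagrangian stationary and Hamiltonian
stable.
\end{dfn}

A surface that minimizes area under compactly supported Lagrangian
deformations is stable. In particular, so is the regular part of a
Schoen-Wolfson minimizer. Special Lagrangians are stable, and so are
the round cylinders $S^1(\rho)\times\R\subset\C\times\C$.

For a surface in $\C^2$, let $\Sigma_R$ be the preimage of the ball
$B(0;R)$. Our first result is:

\begin{thm}\label{bernstein}
Let $\Sigma$ be a connected stable surface, properly immersed in
$\C^2$. Suppose that
\begin{equation}\label{growth}
\liminf_{R\to\infty}\ \frac{\Area(\Sigma_R)}{R^4}\int_{\Sigma_R}|H|^4=0 .
\end{equation}
Then $\Sigma$ is special Lagrangian or, up to a unitary motion, an
embedded round cylinder $S^1(\rho)\times\R$.
\end{thm}

For graded surfaces there is a local estimate, with no assumption on
$H$.

\begin{thm}\label{estimate}
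Let $U$ be an open subset of a Calabi-Yau surface and let $E\subset U$
be compact. There is a constant $C$, depending only on $E$, $U$ and
the ambient metric, such that every graded stable surface properly
immersed in $U$ satisfies
\[\int_{F^{-1}(E)}|H|^4\le C\Area(\Sigma).\]
For $U=B(0;2R)\subset\C^2$ we have, with an absolute constant $C$,
\begin{equation}\label{ssy}
\int_{\Sigma_R}|H|^4\le \frac{C}{R^4}\Area(\Sigma_{2R}).
\end{equation}
\end{thm}

\begin{cor}\label{cor}
A connected stable surface properly immersed in $\C^2$ is special
Lagrangian in each of the following cases.

(i) $\Area(\Sigma_R)=O(R^2)$ and $H\to0$ at infinity.

(ii) $\Area(\Sigma_R)=o(R^4)$ and $\int_\Sigma|H|^4<\infty$.

(iii) $\Area(\Sigma_R)=o(R^4)$ and $\Sigma$ is graded.
\end{cor}

Indeed, (i) and (ii) each imply (\ref{growth}) and exclude the
cylinder, while (iii) follows from (\ref{ssy}).

A single cone $C_{pq}$ with $p\ne q$ has no oriented Lagrangian
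smoothing, because of its Maslov index. For several cones this
obstruction can vanish, as it does in \cite{lw}. Case (i) gives an
obstruction that never vanishes: no stable surface is smoothly
asymptotic to a finite union of cones that includes such a $C_{pq}$.

The estimate also leads to a compactness theorem under an area bound
alone.

\begin{thm}\label{compact}
Let $\Sigma_k$ be graded stable surfaces, properly immersed in an open
subset $U$ of a Calabi-Yau surface, with
$\sup_k\Area(\Sigma_k)<\infty$. Then a subsequence converges to an
integral varifold $V$ with the following properties.

(i) Away from a closed discrete subset of $U$, $V$ is given by a
proper branched Hamiltonian stationary Lagrangian immersion.

(ii) The generalized mean curvature of $V$ is in $L^4_{loc}$ on all of
$U$. Every tangent cone of $V$ is stationary, so none of them is a
cone $C_{pq}$ with $p\neq q$.
\end{thm}

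If $H^1(\Sigma;\R)=0$, a Hamiltonian stationary surface is
automatically graded and Lagrangian stationary. The three theorems
therefore apply to all Hamiltonian stable disks in the sense of Oh
\cite{oh}.

The closest earlier result is due to T.-K. Lee and Y.-I. Lee
\cite{ll}. They determine which Hamiltonian stationary self-shrinkers
in $\C^2$ are Hamiltonian stable, by computing on each surface in the
list of Castro and Lerma \cite{cl}. Theorem \ref{bernstein} needs no
soliton equation or symmetry. It is a Lagrangian counterpart of
Micallef's theorem \cite{mi} that complete oriented parabolic stable
minimal surfaces in $\R^4$ are holomorphic. Theorems \ref{estimate}
and \ref{compact} are modelled on the estimates of Schoen, Simon and
Yau \cite{ssy} and the compactness theorem of Schoen and Simon
\cite{ss}. The compactness theorems for Hamiltonian stationary
Lagrangians of Chen and Ma \cite{cm} and of Chen and Warren \cite{cw}
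do not use stability, but assume a bound on the Willmore energy or on
the total extrinsic curvature.

The main difficulty is that the second variation contains a term,
linear in the second fundamental form, which has no sign. We remove it
by testing simultaneously with the Lagrangian angle and with its
harmonic conjugate $G$. The function $G$ is the Lagrange multiplier of
the Lagrangian constraint; compare the weighted energies in \cite{gor}
and \cite{glo}. On the shrinkers with $p-q=1$, the test function
$\cos\theta$ of \cite{ll} is one of the functions that we use.

Our results concern smooth surfaces and their limits. They do not give
the regularity of general minimizing Lagrangian currents. We also do
not know whether (\ref{growth}) can be replaced by quadratic area
growth alone when $\Sigma$ is not graded.

In \S2 we introduce $G$ and give examples that explain the hypotheses.
The basic identity for the second variation is derived in \S3. The
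three theorems are proved in \S4, \S5 and \S6.

\section{Examples of Lagrangian stationary surfaces}
\subsection{The conjugate of the Lagrangian angle}

\begin{pro}\label{conj}
A surface is Lagrangian stationary if and only if there is a function
$G:\Sigma\to\R$ with $dG=*d\beta$. In that case
\begin{equation}\label{G}
\Delta\beta=\Delta G=0,\qquad |\nabla\beta|=|\nabla G|=|H|,\qquad
\la\nabla\beta,\nabla G\ra=0 .
\end{equation}
\end{pro}

\begin{proof}
The surface is Lagrangian stationary when $\int\alpha\wedge *d\beta=0$
for all closed $\alpha$ with compact support. Taking $\alpha=df$ shows
that $*d\beta$ is closed. By Poincar\'e duality,
$H^1(\Sigma)\cong H^1_c(\Sigma)^*$, it is then exact. The converse
follows from Stokes' theorem, and (\ref{G}) from (\ref{mcv}).
\end{proof}

\subsection{Cylinders and tori}

On the cylinder $F(\theta,s)=(\rho e^{i\theta},s)$ we have
$\beta=\theta+\frac\pi2$, $G=s/\rho$ and $|H|=1/\rho$. The second
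variation, recalled in (\ref{Q}) below, is
\begin{equation}\label{cyl}
Q(f)=\int(\Delta f)^2-\rho^{-4}(\partial_\theta f)^2 .
\end{equation}
It is non-negative, by Fourier expansion in $\theta$. Condition
(\ref{growth}) holds, so both alternatives in Theorem \ref{bernstein}
occur. Letting $\rho\to0$ shows that Theorem \ref{estimate} is false
without a hypothesis on the Maslov class.

The product tori in $\C^2$ are Hamiltonian stable \cite{oh} and
satisfy (\ref{growth}). Thus Lagrangian stationarity cannot be
weakened to Hamiltonian stationarity in Theorem \ref{bernstein}.

\subsection{Cones, shrinkers and expanders}

Let $p>q$ be co-prime positive integers. The cone $C_{pq}$ is
parametrized by $r(\sqrt q\,e^{ip\theta},i\sqrt p\,e^{-iq\theta})$,
$r\ge0$. The shrinker of \cite{lw} is
\[S(\mu,\theta)=(\sqrt q\cosh\mu\,e^{ip\theta},\
i\sqrt p\sinh\mu\,e^{-iq\theta}),\qquad (\mu,\theta)\in\R\times S^1 .\]
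Its metric is $(p\cosh^2\mu+q\sinh^2\mu)(d\mu^2+pq\,d\theta^2)$, and
$d\beta=(p-q)d\theta$. Hence it is Lagrangian stationary, with
$G=-(p-q)\mu/\sqrt{pq}$. It has quadratic area growth and
$|H|=O(|S|^{-1})$. The same is true of the expander. By Corollary
\ref{cor} these annuli are Hamiltonian unstable, in agreement with
\cite[Theorem 3.10 and Remark 3.16]{ll}.

For $(p,q)=(2,1)$ the shrinker doubly covers a M\"obius band, which is
Hamiltonian stable \cite[Theorem 3.2]{ll}. The band is Lagrangian
stationary because its $H^1_c$ vanishes. So orientability is needed in
Theorem \ref{bernstein}. The stable cones $C_{q+1,q}$ show that
Corollary \ref{cor}(i) fails if one singular point is allowed.

\section{Second variation}

In this section $\Sigma$ is Lagrangian stationary and properly
immersed in an open set $U\subset M$. We write $D$ for the ambient
connection and gradient, and $\nabla$, $\Delta$ for the operators of
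$\Sigma$. Ambient functions are identified with their pull-backs, so
that
\begin{equation}\label{lap}
\Delta\chi=\tr_\Sigma D^2\chi+\la H,D\chi\ra .
\end{equation}
The second fundamental form is the symmetric cubic form
$A(X,Y,Z)=\la D_XY,JZ\ra$. In an orthonormal frame, with repeated
indices summed, (\ref{mcv}) reads $A_{iik}=\beta_k$.

Since $M$ is Ricci-flat, Oh's formula \cite[Theorem 3.4]{oh} for the
second variation in the direction $J\nabla f$ is
\begin{equation}\label{Q}
\begin{split}
Q(f)&=\int(\Delta f)^2+B(\nabla f,\nabla f),\\
B(X,Y)&=\la\nabla\beta,X\ra\la\nabla\beta,Y\ra-2A(\nabla\beta,X,Y).
\end{split}
\end{equation}
For complex $f$ we set $Q(f)=Q(\re f)+Q(\im f)$, and we extend the
metric and $B$ complex bilinearly. The trace of $B$ is $-|H|^2$. By
(\ref{G}) we obtain the cancellation on which everything rests:
\begin{equation}\label{trace}
B(\nabla\beta,\nabla\beta)+B(\nabla G,\nabla G)=-|H|^4 .
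\end{equation}

\begin{pro}\label{identity}
Let $a,b>0$ and suppose that $e^{ia\beta}$ is single-valued on
$\Sigma$. Let $\chi\in C_0^\infty(U;\C)$ and
$Y=\im(\bar\chi D\chi)$. Then
\begin{equation}\label{main}
\begin{split}
&\frac1{a^2}Q(\chi e^{ia\beta})
+\frac1{2b^2}Q(\chi e^{ibG})+\frac1{2b^2}Q(\chi e^{-ibG})\\
&=(a^2+b^2-1)\int|\chi|^2|H|^4+\Big(\frac1{a^2}+\frac1{b^2}\Big)Q(\chi)\\
&\quad+4\int|H|^2\big(|\nabla\chi|^2-\re(\bar\chi\Delta\chi)\big)\\
&\quad+\int 4a|H|^2\la Y,\nabla\beta\ra+\frac2aB(Y^\top,\nabla\beta)
-\frac4a\im\big(\la\nabla\chi,\nabla\beta\ra\Delta\bar\chi\big).
\end{split}
\end{equation}
The last line vanishes if $\chi$ is real.
\end{pro}

\begin{proof}
Let $(w,c)$ be one of $(\beta,a)$, $(G,b)$, $(G,-b)$, and put
$f=\chi e^{icw}$. By (\ref{G}),
\[\nabla f=e^{icw}(\nabla\chi+ic\chi\nabla w),\qquad
\Delta f=e^{icw}\big(\Delta\chi+2ic\la\nabla\chi,\nabla w\ra
-c^2|H|^2\chi\big).\]
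Substituting in (\ref{Q}) gives
\[\begin{split}
\frac{Q(f)}{c^2}=\frac{Q(\chi)}{c^2}
&+\int|\chi|^2\big(c^2|H|^4+B(\nabla w,\nabla w)\big)\\
&+\int4|\la\nabla\chi,\nabla w\ra|^2-2|H|^2\re(\bar\chi\Delta\chi)\\
&+\int4c|H|^2\la Y,\nabla w\ra+\frac2cB(Y^\top,\nabla w)
-\frac4c\im\big(\la\nabla\chi,\nabla w\ra\Delta\bar\chi\big).
\end{split}\]
Add these three identities with the weights $1,\frac12,\frac12$. The
last line is odd in $c$, so it drops out for $w=G$. Now use
(\ref{trace}) and
$|\la\nabla\chi,\nabla\beta\ra|^2+|\la\nabla\chi,\nabla G\ra|^2
=|H|^2|\nabla\chi|^2$.
\end{proof}

Two terms on the right of (\ref{main}) still contain $A$. Both can be
estimated without it.

\begin{pro}\label{errors}
There is an absolute constant $C$ such that, for all smooth functions
$\chi$ and vector fields $Y$ with compact support in $U$,
\begin{equation}\label{e1}
|Q(\chi)|\le C\int|D^2\chi|^2+|D\chi||D^3\chi|+|Rm||D\chi|^2,
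\end{equation}
\begin{equation}\label{e2}
\Big|\int B(Y^\top,\nabla\beta)\Big|\le C\int|H|^2|DY| .
\end{equation}
Here $Rm$ is the curvature tensor of $M$.
\end{pro}

\begin{proof}
For (\ref{e1}) we may assume that $\chi$ is real. Move $\Sigma$ by the
ambient Hamiltonian flow of $X=JD\chi$, whose normal part is
$J\nabla\chi$. The derivative of the area at time $t$ is
$\int\chi\,\Delta_t\beta_t\,dA_t$. Since $\Delta_0\beta_0\equiv0$, the
second derivative at $t=0$ depends only on $\chi|_\Sigma$, and it
equals $Q(\chi)$. On the other hand, the second derivative of the area
element under the flow of any ambient vector field is bounded
pointwise by $C(|DX|^2+|X||D^2X|+|Rm||X|^2)$. This proves (\ref{e1}).

For (\ref{e2}), the tensor $P_{ij}=2\beta_i\beta_j-|H|^2\delta_{ij}$
is divergence free because $\beta$ is harmonic. We pair it with
\[\la\nabla_{e_i}(JY)^\top,e_j\ra=\la JD_{e_i}Y,e_j\ra+A(e_i,e_j,Y^\top)\]
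and integrate. The left side contributes zero, and
\[P_{ij}A(e_i,e_j,Y^\top)=2A(\nabla\beta,\nabla\beta,Y^\top)
-|H|^2\la\nabla\beta,Y\ra=-B(Y^\top,\nabla\beta).\]
Hence $\int B(Y^\top,\nabla\beta)=\int P_{ij}\la JD_{e_i}Y,e_j\ra$.
\end{proof}

\section{Proof of Theorem \ref{bernstein}}

Assume that $H\not\equiv0$. For a general Maslov class the smallest
frequency available in (\ref{main}) is $a=1$. There is then no
negative term to absorb the terms that are cubic in $H$. We first
choose complex cut-off functions for which those terms cancel. We then
show that $e^{i\beta}$ and $G$ are Jacobi fields, and finally that
this happens only on a cylinder.

\subsection{The cut-off functions}

Let $x_1,\dots,x_4$ be the real coordinates on $\C^2$. Fix a smooth
function $m\ge0$ on $[0,1)$ with $m=0$ on $[0,\frac14]$ and
$m(s)=1/(1-s)$ near $s=1$. Fix a smooth function
$\kappa:[0,1)\to[0,\frac12]$ which vanishes near $0$ and equals
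$\frac12$ on $[\frac14,1)$. With $m$, $m'$ and $\kappa$ evaluated at
$|x|^2$, define
\[\chi_l^\pm(x)=\frac{e^{-m}}{\sqrt8}\,\sqrt{1\pm\kappa\,(Jx)_l}\
\exp(\pm16\,i\,m'x_l),\qquad l=1,\dots,4,\]
for $|x|<1$, and $\chi_l^\pm=0$ for $|x|\ge1$. These eight functions
are smooth on $\C^2$ and equal $1/\sqrt8$ near the origin. Writing
$\sum$ for the sum over all eight, we have
$\sum|\chi|^2=e^{-2m}\le1$. Since $\la Jx,x\ra=0$ and
$\kappa m'=\frac12m'$,
\[\sum\im(\bar\chi D\chi)
=\frac{\kappa e^{-2m}}4\sum_{l=1}^4(Jx)_l\,D(16m'x_l)=2m'e^{-2m}Jx .\]
Also $D(e^{-2m})=-4m'e^{-2m}x$. Therefore
\begin{equation}\label{cancel}
\sum\Big(2\im(\bar\chi D\chi)+JD|\chi|^2\Big)=0 .
\end{equation}
From now on $\chi$ runs over the rescaled functions
$\chi_l^\pm(x/R)$. They still satisfy (\ref{cancel}), and
$|D^j\chi|\le CR^{-j}$ for $j\le3$.

\subsection{Two Jacobi fields}

Put
\[\sigma=R^{-4}\Area(\Sigma_R),\qquad I=\int_{\Sigma_R}|H|^4,\qquad
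b=(\sigma/I)^{1/4}.\]
By (\ref{growth}), $\sigma I\to0$ along a sequence $R\to\infty$. Since
$I$ is non-decreasing and eventually positive, $\sigma\to0$ and
$b\to0$ along this sequence.

Apply (\ref{main}) with $a=1$ and this $b$, and sum over the eight
functions $\chi$. By (\ref{lap}) and (\ref{mcv}),
\[-4\re(\bar\chi\Delta\chi)=-4\re(\bar\chi\tr_\Sigma D^2\chi)
+2\la JD|\chi|^2,\nabla\beta\ra .\]
The terms cubic in $H$ thus add up to
$2|H|^2\sum\la2Y+JD|\chi|^2,\nabla\beta\ra$, which is zero by
(\ref{cancel}). We estimate the other terms using Proposition
\ref{errors} and $|\Delta\chi|\le C(R^{-2}+R^{-1}|H|)$. This gives
\[\begin{split}
&\sum\Big(Q(\chi e^{i\beta})+\frac1{2b^2}Q(\chi e^{ibG})
+\frac1{2b^2}Q(\chi e^{-ibG})\Big)\\
&\qquad\le b^2I+C(1+b^{-2})\sigma
+C\int_{\Sigma_R}\big(R^{-2}|H|^2+R^{-3}|H|\big)\\
&\qquad\le C\big(\sigma+\sqrt{\sigma I}\,\big).
\end{split}\]
In the last step we used $R^{-3}|H|\le R^{-4}+R^{-2}|H|^2$ and
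$R^{-2}\int_{\Sigma_R}|H|^2\le\sqrt{\sigma I}$. Every term on the left
is non-negative by stability. Hence
\begin{equation}\label{null}
Q(\chi e^{i\beta})\to0,\qquad Q(b^{-1}\chi e^{ibG})\to0 .
\end{equation}

Let $Lf=\Delta^2f-\dv(B\nabla f)$ be the Jacobi operator. Because
$Q\ge0$, the Cauchy-Schwarz inequality gives
$|\int\psi Lf|^2\le Q(\psi)Q(f)$ for real
$\psi\in C_0^\infty(\Sigma)$ and complex $f$ with compact support. Fix
$\psi$. For large $R$ we have $\chi=1/\sqrt8$ near its support.
Moreover $L$ annihilates constants, and $b^{-1}(e^{ibG}-1)\to iG$
smoothly on compact sets. So (\ref{null}) implies
\begin{equation}\label{jacobi}
L(e^{i\beta})=0,\qquad LG=0 .
\end{equation}

\subsection{The cylinder}

We compute on the open set where $h=|H|>0$, in the orthonormal frame
$e_1=\nabla\beta/h$, $e_2=\nabla G/h$. Write $h_i=e_i(h)$,
$c_1=A_{122}$ and $c_2=A_{112}$. Then $A_{111}=h-c_1$ and
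$A_{222}=-c_2$, and the Gauss equation reads
\[K=hc_1-2(c_1^2+c_2^2).\]
The Hessians of $\beta$ and $G$ are trace free, and
$\beta_{1i}=G_{2i}=h_i$. Thus
\[(\beta_{ij})=\begin{bmatrix}h_1&h_2\\h_2&-h_1\end{bmatrix},\qquad
(G_{ij})=\begin{bmatrix}-h_2&h_1\\h_1&h_2\end{bmatrix}.\]
The Codazzi equation gives $\nabla_kA_{ijk}=\beta_{ij}$. For any
function $w$ we therefore have
\[\dv(B\nabla w)=\dv\big(\la\nabla\beta,\nabla w\ra\nabla\beta\big)
-2\big(\beta_{ij}\beta_iw_j+A_{ijk}\beta_{ik}w_j+A_{ijk}\beta_iw_{jk}\big).\]
For $w=G$, the three terms in the last bracket are
\[h^2h_2,\qquad 2h(c_1h_2+c_2h_1),\qquad -h^2h_2+2h(c_1h_2+c_2h_1).\]
For $w=\beta$, the first is $h^2h_1$, and each of the other two is
$h^2h_1-2h(c_1h_1-c_2h_2)$. It follows that
\begin{equation}\label{LG}
LG=-\dv(B\nabla G)=8h(c_1h_2+c_2h_1)
\end{equation}
and
\[\dv(B\nabla\beta)=-4h^2h_1+8h(c_1h_1-c_2h_2).\]

From $\Delta e^{i\beta}=-h^2e^{i\beta}$ we obtain
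\[e^{-i\beta}L(e^{i\beta})=h^4-\Delta(h^2)+B(\nabla\beta,\nabla\beta)
-i\big(4h^2h_1+\dv(B\nabla\beta)\big).\]
Here $B(\nabla\beta,\nabla\beta)=-h^4+2h^3c_1$. Bochner's formula for
the harmonic function $\beta$ gives
$\Delta(h^2)=4|\nabla h|^2+2Kh^2$. Hence
\begin{equation}\label{Lu}
e^{-i\beta}L(e^{i\beta})=4\big(h^2(c_1^2+c_2^2)-|\nabla h|^2\big)
-8ih(c_1h_1-c_2h_2).
\end{equation}
By (\ref{jacobi}), (\ref{LG}) and (\ref{Lu}),
\[(c_1+ic_2)(h_1+ih_2)=0,\qquad h\,|c_1+ic_2|=|h_1+ih_2| .\]
So $c_1=c_2=0$ and $\nabla h=0$. As $\Sigma$ is connected, $h$ is a
positive constant on all of $\Sigma$.

The frame is now parallel on $\Sigma$. Thus $D_{e_1}e_1=hJe_1$, and
all the other $D_{e_i}e_j$ vanish. So $e_2$ is a constant vector, and
$e_1$ lies in the complex line orthogonal to it. The differential of
$F+h^{-1}Je_1$ sends $e_1$ to $0$ and $e_2$ to $e_2$. Hence, after a
unitary motion, $F$ maps into $S^1(1/h)\times\R$. Being a proper local
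isometry, it is a covering of some finite degree $k$.

Scale so that $h=1$. For real $\eta\in C_0^\infty(\R)$, formula
(\ref{cyl}) on the covering gives
\[Q\big(\eta(s)e^{i\theta/k}\big)
=2\pi k\int_\R\big((\eta''-k^{-2}\eta)^2-k^{-2}\eta^2\big)\,ds .\]
If $k\ge2$, this is negative for a slowly varying $\eta$. Therefore
$k=1$, and the theorem is proved. \hfill$\Box$

\section{Proof of Theorem \ref{estimate}}

Since $\Sigma$ is graded, $e^{i\beta/2}$ is single-valued. This is the
only use of that hypothesis. Choose $\eta\in C_0^\infty(U)$ with
$0\le\eta\le1$ and $\eta=1$ on $E$. Apply (\ref{main}) with
$a=b=\frac12$ and $\chi=\eta^2$. The left side is non-negative by
stability, so
\[\frac12\int\eta^4|H|^4\le8Q(\eta^2)
+8\int|H|^2\big(\eta^2|\nabla\eta|^2-\eta^3\Delta\eta\big).\]
By (\ref{lap}) and Young's inequality, the last term is at most
\[\begin{split}
&C\int\eta^2|H|^2\big(|D\eta|^2+|D^2\eta|\big)+\eta^3|H|^3|D\eta|\\
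&\qquad\le\frac14\int\eta^4|H|^4+C\int|D\eta|^4+|D^2\eta|^2 .
\end{split}\]
Together with (\ref{e1}), this gives
\[\int\eta^4|H|^4\le
C\int|D\eta|^4+|D^2\eta|^2+|D\eta||D^3\eta|+|Rm||D\eta|^2\]
with an absolute constant $C$. The integrand on the right is a bounded
ambient function that does not depend on $\Sigma$, which proves the
first assertion. In $\C^2$ we have $Rm=0$, and we can take
$|D^j\eta|\le CR^{-j}$ for $j\le3$. This proves (\ref{ssy}).
\hfill$\Box$

\section{Proof of Theorem \ref{compact}}

We use $(\beta,G)$ to lift the surfaces to pseudo-holomorphic curves
in a fixed six-dimensional manifold. Theorem \ref{estimate} bounds the
area of the lifts. We can then apply the following theorem of
De Lellis, Spadaro and Spolaor \cite{dss}.

\medskip
\noindent{\it Let $\varpi$ be a smooth two-form of comass at most one,
not necessarily closed, on a smooth Riemannian manifold. Let $T$ be a
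two-dimensional integer rectifiable current without boundary such that
$\varpi(\vec T)=1$ holds $\|T\|$-almost everywhere. Then, away from a
closed discrete set, $T$ is a smooth embedded surface with locally
constant multiplicity.}
\medskip

For $s\in\R/2\pi\Z$, define $J_s$ by
$\la J_sX,Y\ra=\re(e^{-is}\Omega)(X,Y)$. This is a parallel orthogonal
complex structure on $M$. Its complex lines are exactly the oriented
Lagrangian planes of angle $s$ \cite{hl}. Let $N=U\times\mathbb T$ with
the product metric, where $\mathbb T=\R^2/(2\pi\Z)^2$ has coordinates
$(s,t)$, and let $\Pi:N\to U$ be the projection. The form
\[\varpi=\re(e^{-is}\Omega)+ds\wedge dt\]
is the fundamental form of the orthogonal almost complex structure
$\hat J=J_s\oplus i$ on $N$. By Wirtinger's inequality it has comass
one, with equality exactly on the $\hat J$-complex lines.

Consider the proper immersions
$\hat F_k=(F_k,\beta_k,G_k):\Sigma_k\to N$. By Proposition \ref{conj},
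the metric induced by $\hat F_k$ is $1+|H_k|^2$ times the one induced
by $F_k$, and
\[\hat F_k^*\varpi=(1+|H_k|^2)\,dA .\]
The currents $T_k=(\hat F_k)_\#[\Sigma_k]$ thus have no boundary in
$N$ and satisfy $\varpi(\vec T_k)=1$. By Theorem \ref{estimate}, their
masses are locally uniformly bounded.

By the Federer-Fleming compactness theorem, a subsequence converges to
an integer rectifiable current $T$ without boundary. For
$0\le\phi\in C_0^\infty(N)$,
\[\|T\|(\phi)\le\lim\|T_k\|(\phi)=\lim T_k(\phi\varpi)
=T(\phi\varpi)\le\|T\|(\phi).\]
Hence $\varpi(\vec T)=1$ and $\|T_k\|\to\|T\|$. By Reshetnyak's
continuity theorem \cite[Theorem 2.39]{afp}, the associated varifolds
converge. Since $\Pi$ is proper, the varifolds of $\Sigma_k$ converge
to the push-forward $V$ of the varifold of $T$. In particular $V$ is
integral.

We now prove (i). By the theorem quoted above, away from a closed
discrete set $\hat Z\subset N$ the current $T$ is a smooth
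$\hat J$-holomorphic curve $\Gamma$. We repeat each component of
$\Gamma$ according to its multiplicity. In a holomorphic coordinate
$u+iv$ on $\Gamma$, the function $s+it$ is holomorphic, and
$F=\Pi|_\Gamma$ satisfies $F_v=J_sF_u$. Differentiating, we find
\[D_uF_u+D_vF_v=\frac{\partial J_s}{\partial s}\,(s_vF_u-s_uF_v).\]
By the Hartman-Wintner theorem \cite{hw}, on each component $F$ is
either constant or a branched conformal immersion. In the second case
it is Lagrangian with the harmonic angle $s$, so it is Hamiltonian
stationary.

A component on which $F$ is constant is a whole fiber of $\Pi$, up to
finitely many points. It has area $4\pi^2$, so only finitely many such
components lie over a compact subset of $U$. Their images, together
with $\Pi(\hat Z)$, form a closed discrete subset of $U$. Over its
complement $F$ is proper and represents $V$. This proves (i).

For (ii), let $X$ be a smooth vector field supported in a compact set
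$E\subset U$. Theorem \ref{estimate} and H\"older's inequality give
\[|\delta V(X)|=\lim\Big|\int_{\Sigma_k}\la H_k,X\ra\Big|
\le C(E)\Big(\int|X|^{4/3}\,d\|V\|\Big)^{3/4}.\]
So the first variation of $V$ is given by a generalized mean curvature
in $L^4_{loc}$. The exponent exceeds the dimension. By the
monotonicity formula \cite{si}, tangent cones exist at every point of
the support and are stationary. A cone $C_{pq}$ with $p\ne q$ has
non-zero mean curvature, so it cannot occur. \hfill$\Box$

\end{document}
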